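# The local–global principle for positive definite quadratic forms in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theorem of Duke and Schulze-Pillot from ternary forms to every rank. Outside finitely many square classes of determinants, a positive form of rank $n$ primitively represents every form of rank $n-2$ and large minimum that it primitively represents locally. The number of representations is asymptotic to Siegel's average. Neither the square classes nor the codimension can be improved. The proof also gives the Michel–Venkatesh mixing conjecture for definite quaternion algebras over $\mathbb Q$.

## 1. Introduction

A *lattice* is a free $\mathbb Z$-module with a positive definite, integer-valued symmetric bilinear form. A *primitive representation* of $M$ by $L$ is an isometric embedding with torsion-free cokernel. Let $r(M,L)$ be their number, and let $r(M,\operatorname{gen}L)$ and $r(M,\operatorname{spn}L)$ be the usual weighted averages over the genus and the spinor genus. The genus average is a product of local densities. It is positive exactly when $L$ primitively represents $M$ over every $\mathbb Z_p$.

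Kane and Sun [KS] ask when a ternary sum of squares and triangular numbers represents all large integers. Their answer rests on the theorem of Duke and Schulze-Pillot [DSP]: outside finitely many square classes, a ternary lattice primitively represents every large integer that it primitively represents locally. This is the case $(m,n)=(1,3)$ of the basic problem of the subject, the local–global principle for $L$ of rank $n$ and $M$ of rank $m$ and large minimum.

The best previous results in higher rank are as follows.

* Hsia, Kitaoka and Kneser [HKK] treated $n\ge 2m+3$.
* Ellenberg and Venkatesh [EV] treated $n-m\ge5$.
* Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW] treated $n-m\ge3$, effectively.
* For $n-m=2$ the stabilizer of a representation is a torus, so unipotent dynamics does not apply. The conjecture recorded in [KWY1] says that $r(M,\operatorname{spn}L)>0$ implies $r(M,L)>0$ once $\min M$ is large. Kim, Wieser and Yang [KWY1, KWY2] proved this for $(m,n)=(2,4)$, for primitive binary forms satisfying splitting conditions at two fixed primes.

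For $n\ge5$ I know of no previous local–global theorem in codimension two, even under the generalized Riemann hypothesis.

**Theorem 1.** *Let $L$ be a lattice of rank $n\ge3$, let $\varepsilon>0$ and let $N\ge1$. There is a constant $C$ such that the following hold for every lattice $M$ of rank $n-2$ with $\min M>C$.*

*(a) If the squarefree part of $\det M$ exceeds $C$, then*
$$|r(M,L)-r(M,\operatorname{gen}L)|\le\varepsilon\, r(M,\operatorname{gen}L).$$

*(b) Under the same hypothesis, given primitive representations $x_p:M_p\to L_p$ for all $p$, there is a primitive representation $x:M\to L$ with $x\equiv x_p \pmod{NL_p}$ for all $p$.*

*(c) If $n$ is odd, then, with no hypothesis on $\det M$,*
$$|r(M,L)-r(M,\operatorname{spn}L)|\le\varepsilon\, r(M,\operatorname{spn}L).$$

Thus the conjecture holds for all odd $n$, and for all even $n$ outside finitely many square classes. Part (b) allows congruence conditions such as the parity conditions of [KS]. The restrictions are necessary.

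**Proposition 2.** *For $n=16$, the conjecture as stated above is false. Part (a) is also false for $M$ of rank $n-1$.*

Theorem 1 follows from an equidistribution theorem. Put $V=L\otimes\mathbb Q$ and $G=SO(V)$. We call the following subgroups *standard*. In both cases $W\ne0$ is a rational subspace, and the group acts trivially on $W^\perp$.

* **Type O:** $SO(W)$ with $\dim W\ge3$.
* **Type U:** the centralizer $U(W,J)$ in $SO(W)$ of a rational skew endomorphism $J$ of $W$ with $J^2=-d$, where $d\ge1$ is squarefree.

For a plane $\Pi$, the group $SO(\Pi)$ is of type U, with $d$ the squarefree part of $\det\Pi$. We call it a *plane torus*.

Let $\mu_H$ be the invariant probability measure on the compact set $[H]=H(\mathbb Q)\backslash H(\mathbb A)\subset[G]$. A sequence of standard subgroups is *generic* if no proper standard subgroup of $G$ contains infinitely many of its terms.

**Theorem 3.** *If $(H_i)$ is generic, then every weak limit of $\mu_{H_i}$ is invariant under $\operatorname{Spin}(V)(\mathbb A)$.*

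**Corollary 4 (mixing).** *Let $B$ be a definite quaternion algebra over $\mathbb Q$ and $\mathbf P=B^\times/\mathbb G_m$. Let $\mathbf S_i\subset\mathbf P$ be the tori of quadratic subfields $K_i$ with $|\operatorname{disc}K_i|\to\infty$. Let $g_i\in\mathbf P(\mathbb A)$ and $s_i\in\mathbf S_i(\mathbb A)$ be such that the sets $g_i^{-1}\mathbf S_i(\mathbb Q)s_ig_i$ eventually avoid every compact set. For Haar-random $t\in[\mathbf S_i]$, every weak limit of the law of $(tg_i,ts_ig_i)\in[\mathbf P]^2$ is invariant under $B^1(\mathbb A)^2$.*

This is the definite case of a conjecture of Michel and Venkatesh [MV]. Khayutin [Kh] needed splitting conditions at two fixed primes. Blomer, Brumley and Khayutin [BBK] assumed the Riemann hypothesis for automorphic $L$-functions of higher degree. See [BBR] for the related problem with two distinct algebras.

**The analytic input.** Apart from classical results, we use one recent theorem, from the 2026 preprint [OAI]:

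> **(Z)** No Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$.

The full Riemann hypothesis for these functions has since been announced; see [Ba]. We use (Z) only for quadratic characters, and only to count split primes in (7). Any fixed zero-free half-plane would do. We do not compute $C$.

**Method.** Each point of a torus orbit determines an isotropic line over an imaginary quadratic field. The proof has three steps.

1. These lines do not concentrate on subvarieties of small degree. This adapts Edixhoven's use of Hecke correspondences and Bézout's theorem for the André–Oort conjecture [Ed].
2. An interpolation determinant then shows that the lines are spread out modulo most small split primes, up to a power of a logarithm. This is the determinant method [HB], used in the spirit of Walsh's inverse sieve theorem [Wa].
3. The line modulo $p$ determines a Kneser $p$-neighbour on the same orbit. The spectral gap and an averaging in the spirit of Linnik's method absorb the logarithmic loss.

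## 2. Preliminaries

Identify $L$ with $\mathbb Z^n$. Fix a compact set $\Omega\subset G(\mathbb A)$ with $G(\mathbb Q)\Omega=G(\mathbb A)$, and a Borel section $\omega:[G]\to\Omega$. Fix a multiple $N_0$ of $2\det L$ such that $N_0g_f^{\pm1}$ is integral for all $g\in\Omega$. For $g\in G(\mathbb A)$ put $L_g=V\cap g_f\widehat{\mathbb Z}^n$.

Implied constants may depend on these data and on the test functions. Exponents written $O(1)$ depend only on $n$.

### 2.1. Heights and cells

The *height* of a rational tensor is the maximum of its common denominator and the absolute values of its entries. By Cramer's rule, linear algebra in bounded dimension increases heights at most polynomially.

For standard $H$, let $\pi_W$ be the orthogonal projection onto $W$. Extend $J$ by zero, and put $J=0$ in type O. Let $\Delta(H)$, the *height of $H$*, be the larger of the heights of $\pi_W$ and $J$. Then $d\ll\Delta(H)^2$, and there are $\ll X^{O(1)}$ standard groups of height at most $X$. The height of $SO(\Pi)$ is polynomially bounded in that of $\pi_\Pi$.

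Suppose that $\gamma\in G(\mathbb Q)$, $h\in H(\mathbb A)$ and $g=\gamma h\in\Omega$. Then
$$\gamma\pi_W\gamma^{-1}=g\pi_Wg^{-1},\qquad \gamma J\gamma^{-1}=gJg^{-1},\qquad\gamma(1-\pi_W)=g(1-\pi_W).$$
Hence
$$\Delta(\gamma H\gamma^{-1})\asymp\Delta(H).\tag{1}$$

For $y\in[H]$ write $\omega(y)=\gamma h$ in this way, and put $c(y)=\gamma H(\mathbb Q)$. This coset is well defined. It is determined by $\gamma J\gamma^{-1}$ and $\gamma(1-\pi_W)$, so it takes $\ll\Delta(H)^{O(1)}$ values.

Let $\mathcal K(N)\subset H(\mathbb A_f)$ be the group of integral matrices congruent to $1$ modulo $N$. For $0<\eta<1$ put
$$\mathcal U=\{u\in H(\mathbb A):u_f\in\mathcal K(N),\ \|u_\infty-1\|\le\eta\},$$
where $\|\cdot\|$ is the operator norm on the Euclidean space $V_{\mathbb R}$.

Partition $[H]$ according to $c(y)$, the class of $N_0\omega(y)_f$ modulo $N_0^2N$, and the position of $\omega(y)_\infty$ to within $\eta$. This gives $\ll(\Delta(H)N/\eta)^{O(1)}$ *cells*, and
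$$\omega(y_0)^{-1}\omega(y)\in\mathcal U\quad\text{if }y_0,y\text{ lie in the same cell}.\tag{2}$$

In particular, $\mathcal U$ has Haar measure at least the reciprocal of the number of cells. The map $u\mapsto yu$ has bounded fibres on $\mathcal U$, because finite subgroups of $GL_n(\mathbb Q)$ have bounded order. So every set $y\,\mathcal U$ has measure $\gg(\Delta(H)N/\eta)^{-O(1)}$. It follows that if $\phi$ is $\mathcal K(N)$-invariant and $O(1)$-Lipschitz for the action of $H(\mathbb R)$, then
$$\|\phi\|_\infty\ll\eta+(\Delta(H)N/\eta)^{O(1)}\|\phi\|_{L^2(\mu_H)}.\tag{3}$$

### 2.2. A plane torus inside a standard group

For the rest of §2, let $T=SO(\Pi)=U(\Pi,J_T)$ be a plane torus properly contained in a standard group $H$. Put $K=\mathbb Q(\sqrt{-d})\subset\mathbb C$, where $J_T^2=-d$ on $\Pi$. We have $\Pi\subset W$, and in type U we have $J|_\Pi=\pm J_T$.

The eigenlines $\ell,\bar\ell\subset\Pi\otimes K$ of $J_T$ are isotropic. Their projectors are
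$$e,\ \bar e=\tfrac12\big(\pi_\Pi\pm J_T/\sqrt{-d}\big).$$
The cocharacter
$$\lambda(z)=ze+z^{-1}\bar e+1-\pi_\Pi$$
of $T$ grades every representation by weights.

Let $\mathcal W$ be $W_{\mathbb C}$ in type O, and the $J$-eigenspace containing $\ell$ in type U. Let $\mathcal F$ be the variety of isotropic lines in $\mathcal W$. It is an irreducible quadric or a projective space, of dimension $\rho$ with $1\le\rho\le n-2$.

The Lie algebra $\mathfrak h_{\mathbb C}$ is $\mathfrak{so}(\mathcal W)$ or $\mathfrak{gl}(\mathcal W)$. In both cases one checks directly that:

* $\mathfrak h_{\mathbb C}=\mathfrak h_{-1}\oplus\mathfrak h_0\oplus\mathfrak h_1$, $\ \mathcal W_1=\ell$, and $\dim\mathfrak h_{\pm1}=\dim\mathcal W_0=\rho$;
* $\mathfrak t$ and $\mathfrak h_{\pm1}$ generate $\mathfrak h_{\mathbb C}$, so no proper ideal contains $\mathfrak t$;
* the derived group of $H(\mathbb R)$ is transitive on $\mathcal F$.

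### 2.3. Characters

Let $\theta$ be the spinor norm. A *spinor character* is a function $\psi\circ\theta$ on $[G]$, where $\psi$ is an idele class character with $\psi^2=1$.

Let $\widetilde H$ be $\operatorname{Spin}(W)$ or $SU(W,J)$, according to the type, and put
$$E_H\phi(h)=\int_{[\widetilde H]}\phi(\tilde hh)\,d\tilde h.$$
This operator commutes with right translations and with multiplication by spinor characters, and it does not increase sup norms. It is the orthogonal projection onto the closed span of the spinor characters in type O (see [OM, 101:8]), and of the automorphic characters of the determinant in type U.

Put $\kappa=\chi_K\circ\theta$ in type O, where $\chi_K$ is the quadratic character of $K$. Put $\kappa=0$ in type U. For continuous $\phi$,
$$\int E_H\phi\,d\mu_T=\int\phi\,(1+\kappa)\,d\mu_H.\tag{4}$$
It suffices to check this on characters. In type O, $\theta(T(\mathbb A))$ consists of the norms from $K$, so $\psi\circ\theta$ is trivial on $T(\mathbb A)$ exactly when $\psi\in\{1,\chi_K\}$. In type U, the determinant maps $T$ isomorphically onto the norm-one torus of $K$.

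### 2.4. Neighbours

Call a prime $p$ *good* if it splits in $K$ and divides neither $N_0$ nor the denominators of $\pi_\Pi,J_T,\pi_W,J$. For each good $p$ choose a prime $\mathfrak p\mid p$ of $K$, which embeds $K$ in $\mathbb Q_p$. Put
$$a_p=\lambda(p^{-1})\in T(\mathbb Q_p),\qquad\mathcal K_p=H(\mathbb Q_p)\cap GL_n(\mathbb Z_p).$$
The group $\mathcal K_p$ is the special orthogonal group of a unimodular $\mathbb Z_p$-lattice, or a general linear group over $\mathbb Z_p$. We have:
$$\text{for }u\in\mathcal K_p,\text{ the line }u\ell\bmod p\text{ takes }O(p^\rho)\text{ values and determines }ua_p\mathcal K_p.\tag{5}$$

The count holds because the line lies on the reduction of $\mathcal F$. For the second assertion, let $v$ generate $\ell\cap L_p$. Then
$$a_pL_p=\mathbb Z_p\,v/p+\{x\in L_p:(x,v)\equiv0\bmod p\}.$$
If $u$ fixes $\ell\bmod p$, then $uv=bv+px$ with $b$ a unit. Isotropy of $uv$ gives $(x,v)\equiv0\bmod p$, so $ua_pL_p=a_pL_p$. This proves (5).

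On $\mathcal K_p$-invariant functions on $[H]$ define the Hecke operator
$$\tau_p\phi(y)=\int_{\mathcal K_p}\phi(yua_p)\,du.$$
We use the standard spectral gap, with a constant independent of $H$ and $p$:
$$\|\tau_p\phi\|_2\ll p^{-1/4}\|\phi\|_2\qquad\text{if }E_H\phi=0.\tag{6}$$

Here is its source. By strong approximation, an automorphic representation in $\ker E_H$ has no $\widetilde H(\mathbb Q_p)$-fixed vector. If $H$ is orthogonal in at least five variables, or unitary in at least three, then $\widetilde H$ is almost simple of rank at least two over $\mathbb Q_p$. In that case [Oh, Theorem 1.1] bounds the spherical function at $a_p$ by $2\sqrt p/(p+1)$. Otherwise $\widetilde H$ is the norm-one group of a quaternion algebra over $\mathbb Q$ or over a quadratic étale algebra. Then (6) follows from the Jacquet–Langlands correspondence and the bound $1/4$ of [GJ] towards the Ramanujan conjecture for $GL_2$.

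## 3. A torus orbit fills its smallest envelope of small height

In this section all objects depend on an index $i$, which we suppress. We are given $D=D_i\to\infty$, and we put $\Lambda=\log D$. Fix a nonprincipal ultrafilter on the indices. Assertions are meant for a set of indices in the ultrafilter, and limits are taken along it.

A quantity is *small* if it is at most $D^\epsilon$ for every fixed $\epsilon>0$. It is *negligible* if it is at most $D^{-\epsilon}$ for some fixed $\epsilon>0$. A positive quantity is non-negligible exactly when its reciprocal is small. A small multiple of a negligible quantity is negligible. A bound proved for every sequence of choices holds uniformly, since we may make the worst choice at each index.

A sequence of real functions on $[G]$ is *uniformly smooth* if it is uniformly bounded, uniformly Lipschitz for the action of $G(\mathbb R)$, and invariant under one fixed compact open subgroup of $G(\mathbb A_f)$.

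**Proposition 5.** *Let $T$ be a plane torus with $\Delta(T)\le D$. Let $H$ have least dimension among the standard groups of small height that contain $T$. Then for uniformly smooth $f$ and arbitrary spinor characters $\chi$,*
$$\int f\chi\,d\mu_T=\int f\chi\,(1+\kappa)\,d\mu_H+o(1).$$

Such an $H$ exists because $G$ has bounded height. If $H=T$, then $\kappa=0$ and there is nothing to prove, so assume $H\ne T$. Enlarge $N_0$ so that $f$ has level $N_0$.

By (Z) and the explicit formula,
$$\sum_{p\le x}\chi_K(p)\log p\ll x^{7/8}\log^2(4dx).$$
Only $O(\Lambda)$ split primes fail to be good. So the set $\mathcal P(P)$ of good primes in $(P,2P]$ satisfies
$$|\mathcal P(P)|\asymp P/\log P\qquad(P\ge\Lambda^{20}).\tag{7}$$

For $y\in[T]$ write $\omega(y)=\gamma t$ with $\gamma\in G(\mathbb Q)$ and $t\in T(\mathbb A)$. Let $T_y,H_y,e_y,\lambda_y$ be the conjugates of $T,H,e,\lambda$ by $\gamma$, and put $\ell_y=\gamma\ell$ and $\mathcal F_y=\gamma\mathcal F$. These do not depend on the choice of $\gamma$. Moreover $H_y$ and $\mathcal F_y$ depend only on $c(y)=\gamma H(\mathbb Q)$.

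By (1), the entries and denominator of $e_y$ are at most $D^{O(1)}$. Hence $\ell_y$ is spanned by a vector $v_y\in\mathcal O_K^n$ with entries of size at most $D^{O(1)}$. At a good prime, $e_y$ and $\bar e_y$ are $\mathfrak p$-integral, and
$$\ell_y=\omega(y)_p\,\ell\quad\text{in }\mathbb P^{n-1}(\mathbb Q_p).\tag{8}$$

### 3.1. Invariant tensors

**Lemma 6.** *Let $u$ be a rational tensor on $V$ of bounded order and small height. If $T_y$ fixes $u$, then $H_y$ fixes $u$.*

*Proof.* By (1), conjugation by $\gamma$ preserves, up to constants, the height of every standard group containing $T$. So the pair $(T_y,H_y)$ has the same minimality property as $(T,H)$, and we drop the subscript $y$.

Let $\mathfrak c\supset\mathfrak t$ be the annihilator of $u$ in $\mathfrak h$. Let $\mathcal E$ be the algebra of rational endomorphisms of $W$ commuting with $\mathfrak c$ and $J$, extended by zero on $W^\perp$. Both have bases of small height. Since $\mathcal E$ is closed under adjoints, it is spanned by symmetric and skew elements $b$ of small height.

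Suppose $b$ is symmetric. It commutes with $J_T$, so it acts on $\Pi$ as a rational scalar $a$. Being an eigenvalue of $b$, this scalar has small height. The space $W'=W\cap\ker(b-a)$ contains $\Pi$ and is $J$-stable. So $SO(W')$ in type O, or $U(W',J)$ in type U, is a standard group of small height containing $T$. Minimality gives $W'=W$, so $b$ is scalar on $W$.

Suppose $b$ is skew. In type U, $bJ$ is symmetric, so $b\in\mathbb QJ$. In type O, $b^2$ is scalar on $W$. If $b\ne0$, its centralizer in $SO(W)$ is a group of type U and small height that contains $T$. This contradicts minimality.

Thus $\mathcal E=\mathbb Q\pi_W+\mathbb QJ$. The unitary $\mathfrak c$-module $\mathcal W$ therefore has scalar commutant, so it is irreducible.

Since $\mathfrak t\subset\mathfrak c$, the algebra $\mathfrak c_{\mathbb C}$ is graded. The subalgebra $\mathfrak c_0+\mathfrak c_1$ preserves $\ell$. By the Poincaré–Birkhoff–Witt theorem, $\ell$ generates $\mathcal W$ under $\mathfrak c_{-1}$, so $\mathcal W_0=\mathfrak c_{-1}\ell$. Comparing dimensions gives $\mathfrak c_{-1}=\mathfrak h_{-1}$, and complex conjugation gives $\mathfrak c_1=\mathfrak h_1$. By §2.2, $\mathfrak c=\mathfrak h$. As $H$ is connected, it fixes $u$. ∎

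### 3.2. A zero estimate

The degree of an algebraic set is the sum of the degrees of its irreducible components.

**Lemma 7.** *If $Z\subset\mathbb P^{n-1}_{\mathbb C}$ has small degree and dimension less than $\rho$, then $\mu_T\{y:\ell_y\in Z\}$ is negligible.*

*Proof.* Take a counterexample $Z$ of least dimension. We may assume it is irreducible. Since $c(y)$ takes a small number of values, there is a coset $c$ for which
$$A=\{y\in[T]:\ell_y\in Z,\ c(y)=c\}$$
has non-negligible measure $2\alpha$. Put $P=\Lambda^{20}/\alpha$, which is small.

*Step 1: many rational symmetries of $Z$.* Let $\Sigma$ be the set of $\delta\in G(\mathbb Q)$ with denominator at most $4N_0^2P^2$. Its cardinality is small, because $G(\mathbb R)$ is compact.

If $\delta\in\Sigma$ and $\delta Z\ne Z$, then $Z\cap\delta^{-1}Z$ has smaller dimension than $Z$. By Bézout's theorem its degree is at most $(\deg Z)^2$. By the minimality of $\dim Z$, the points $y$ with $\ell_y$ in one of these intersections form a set of negligible measure. Removing them from $A$ leaves a set $A'$ of measure at least $\alpha$.

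Each $a_p$ preserves $\mu_T$. So there is $z\in[T]$ with $za_p\in A'$ for at least $\alpha|\mathcal P(P)|\gg\Lambda^{19}$ primes $p\in\mathcal P(P)$. Let $q$ be one of these primes, let $\mathcal R$ be the set of the others, and put $y=za_q$. For $p\in\mathcal R$ define $\delta_p\in G(\mathbb Q)$ by
$$\omega(za_p)=\delta_p\,\omega(y)\,a_q^{-1}a_p .$$

The denominator of $\delta_p$ divides $N_0^2pq$, so $\delta_p\in\Sigma$. We have $c(za_p)=\delta_pc(y)$, so $\delta_p\in H_y(\mathbb Q)$. We also have $\delta_p\ell_y=\ell_{za_p}\in Z$. Since $y\in A'$, it follows that $\delta_pZ=Z$.

Put $b_p=\omega(y)_pa_p\omega(y)_p^{-1}=\lambda_y(p^{-1})$. Reading the defining equations at the place $p$ gives
$$\delta_pb_p\in GL_n(\mathbb Z_p),\qquad\delta_{p'}\in GL_n(\mathbb Z_p)\quad(p'\in\mathcal R,\ p'\ne p).\tag{9}$$
Let $\Gamma$ be the group generated by the $\delta_p$.

*Step 2: $\Gamma$ and $H_y$ have the same invariants in $\operatorname{End}(\operatorname{End}V)$.* The $\Gamma$-invariants are cut out by linear equations of small height, so they have a basis of integral tensors $u$ of small height. Write $u=\sum u_j$, where $u_j$ has weight $j$ under $\lambda_y$. By (9), for $p\in\mathcal R$ the tensor
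$$\sum_jp^ju_j=b_p^{-1}u=(\delta_pb_p)^{-1}u$$
is $p$-integral. The weight projectors are $\mathfrak p$-integral, so $u_j\equiv0\bmod\mathfrak p$ for $j<0$.

The entries of $u_j$ lie in $K$ and have size and denominator at most $D^{O(1)}$. A nonzero such number is divisible by only $O(\Lambda)$ primes. Hence $u_j=0$ for $j<0$, and by complex conjugation also for $j>0$. So $T_y$ fixes $u$, and Lemma 6 shows that $H_y$ does.

*Step 3: $\Gamma$ is large.* Let $S$ be the closure of $\Gamma$ in the compact group $H_y(\mathbb R)$, and let $\mathfrak s$ be its Lie algebra. Compact linear groups are algebraic and $\Gamma$ consists of rational points, so $\mathfrak s$ is defined over $\mathbb Q$. The orthogonal projection of $\operatorname{End}V_{\mathbb R}$ onto $\mathfrak s$ is $\Gamma$-invariant. By Step 2, $\mathfrak s$ is an ideal of $\mathfrak h_y$.

Put $\mathfrak b=[\mathfrak h_y,\mathfrak h_y]\cap\mathfrak s^\perp$. This is a rational semisimple ideal, and $\mathfrak s$ centralizes it. So $\Gamma$ acts on $\mathfrak b$ through a finite group of rational matrices, whose order is bounded in terms of $n$.

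Hence $\delta_p$ and $\delta_{p'}$ act identically on $\mathfrak b$ for some distinct $p,p'\in\mathcal R$. By (9), $b_p$ then stabilizes the lattice $\mathfrak b_{\mathbb Q_p}\cap M_n(\mathbb Z_p)$. So all weights of $\lambda_y$ on $\mathfrak b$ vanish. The centralizer of $\mathfrak b$ is thus an ideal containing $\mathfrak t_y$, and so equals $\mathfrak h_y$. Therefore $\mathfrak b=0$.

It follows that $S$ contains the derived group of $H_y(\mathbb R)$. Then $Z\supset S\ell_y=\mathcal F_y$, which contradicts $\dim Z<\rho$. ∎

### 3.3. Spreading modulo primes

**Lemma 8.** *Let $A\subset[T]$ have non-negligible measure, with $c(y)$ constant on $A$. Let $P\ge\Lambda^{20}$ be small, and put $\mathcal P=\mathcal P(P)$. For $p\in\mathcal P$ let $S_p\subset\mathbb P^{n-1}(\mathbb F_p)$ satisfy $|S_p|\le P^\rho\Lambda^{-2n}$. Then*
$$\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\mu_T\{y\in A:\ \ell_y\bmod\mathfrak p\in S_p\}\ll\frac{\mu_T(A)}\Lambda .$$

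*Proof.* Let $\mathcal F'$ be the common value of $\mathcal F_y$ on $A$, and put $k=\lfloor P/\Lambda^2\rfloor$. Choose monomials $m_1,\dots,m_r$ that form a basis for the forms of degree $k$ restricted to $\mathcal F'$. The number $r$ is small, and
$$r\ge\binom{k+\rho}{\rho}\gg P^\rho\Lambda^{-2\rho}.$$
In particular $|S_p|\ll r/\Lambda$.

Choose $y_1,\dots,y_r$ independently from $\mu_T$ conditioned on $A$, and put
$$\mathcal D=\det\big(m_b(v_{y_a})\big)_{a,b\le r}\in\mathcal O_K.$$

Given fewer than $r$ points of $\mathcal F'$, some form of degree $k$ vanishes at them without vanishing identically on $\mathcal F'$. The next row can lie in the span of their rows only if that form vanishes at the next point. By Lemma 7 this has negligible probability, uniformly in the form. Since $r$ is small, $\mathcal D=0$ has negligible probability.

Suppose that $\mathcal D\ne0$. Then $\log N_{K/\mathbb Q}\mathcal D\ll rk\Lambda$. Let $n_p$ be the number of indices $a$ with $\ell_{y_a}\bmod\mathfrak p\in S_p$. Modulo $\mathfrak p$, the rows whose lines have a given reduction span a space of dimension at most one. So the matrix has corank at least $n_p-|S_p|$ modulo $\mathfrak p$, and $\operatorname{ord}_{\mathfrak p}\mathcal D\ge n_p-|S_p|$. Using (7), we get
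$$\sum_{p\in\mathcal P}n_p\le\sum_{p\in\mathcal P}|S_p|+O\Big(\frac{rk\Lambda}{\log P}\Big)\ll\frac{r|\mathcal P|}\Lambda .$$
When $\mathcal D=0$ we use the trivial bound $n_p\le r$. Taking expectations proves the lemma. ∎

### 3.4. Proof of Proposition 5

Put $f_0=f-E_Hf$ on $[H]$. By (4), it suffices to show that $\int f_0\chi\,d\mu_T\to0$.

*Step 1: averaging.* Put $\eta=\Lambda^{-4n}$. Choose a set $\mathcal Q\subset\mathcal P(\Lambda^{20})$ of $s\ll\log\Lambda$ primes with $(3/4)^s\le\eta$. Let $R_q$ be right translation by $a_q$, and define
$$F=\prod_{q\in\mathcal Q}\frac{1+\chi(a_q)R_q}2\,f_0 .$$
The function $F$ is bounded and $O(1)$-Lipschitz. It is invariant under $\mathcal K(N)$, where $N=N_0\prod_{q\in\mathcal Q}q^2$. This $N$ is small, since $\log N\ll(\log\Lambda)^2$.

The invariance of $\mu_T$ gives
$$\Big|\int f_0\chi\,d\mu_T\Big|=\Big|\int F\chi\,d\mu_T\Big|\le\int|F|\,d\mu_T.\tag{10}$$

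In $L^2(\mu_H)$ we have
$$\|F\|_2^2=\Big\langle\prod_{q\in\mathcal Q}\Big(\frac12+\frac{\chi(a_q)}4(R_q+R_q^{-1})\Big)f_0,\ f_0\Big\rangle .$$
The function $f_0$ is invariant under every $\mathcal K_q$, and operators at different primes commute. So we may replace $R_q$ and $R_q^{-1}$ by $\tau_q$ and its adjoint. By (6), these have norm at most $1/2$ on $\ker E_H$. Hence $\|F\|_2^2\ll(3/4)^s\le\eta$.

*Step 2: $F$ is tiny on most neighbours.* Take $P=(\Delta(H)N/\eta)^{C_1}$ with $C_1$ a large constant. Then $P$ is small, and no $p\in\mathcal P=\mathcal P(P)$ divides $N$. By (3) and (6), for these $p$,
$$\|\tau_p(F^2-E_H(F^2))\|_\infty\ll\eta .$$
The function $E_H(F^2)$ factors through an abelian quotient and is $\mathcal K_p$-invariant, so $\tau_pE_H(F^2)=R_pE_H(F^2)$. Therefore (4) gives
$$\int\tau_p(F^2)\,d\mu_T\le2\|F\|_2^2+O(\eta)\ll\eta .$$
By Markov's inequality, the set
$$B_p=\{y\in[T]:\tau_p(F^2)(y)>\Lambda\eta\}$$
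has measure $O(1/\Lambda)$.

*Step 3: the orbit rarely picks a bad neighbour.* Intersect $[T]$ with the cells of §2.1 for the parameters $N$ and $\eta$. The number $n_0$ of cells is small. Discard the intersections of measure less than $1/(n_0\Lambda)$, which together have measure at most $1/\Lambda$. Let $A$ be one of the remaining intersections, and let $p\in\mathcal P$.

If $A\subset B_p$, put $S_p=\emptyset$. Otherwise choose $y_0\in A\setminus B_p$ and put
$$S_p=\{\omega(y_0)_p\,u\ell\bmod p:\ u\in\mathcal K_p,\ |F(y_0ua_p)|>1/\Lambda\}.$$
By (5) and Chebyshev's inequality,
$$|S_p|\ll p^\rho\Lambda^2\,\tau_p(F^2)(y_0)\ll P^\rho\Lambda^{3-4n}.$$
So the sets $S_p$ satisfy the hypothesis of Lemma 8.

Now let $y\in A\setminus B_p$ with $\ell_y\bmod\mathfrak p\notin S_p$. By (2), $\omega(y)=\omega(y_0)u$ with $u\in\mathcal U$. By (8), $\ell_y=\omega(y_0)_pu_p\ell$, so $|F(y_0u_pa_p)|\le1/\Lambda$. The other components of $u$ commute with $u_pa_p$ and change $F$ by $O(\eta)$. Hence $|F(ya_p)|\ll1/\Lambda$.

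Apply Lemma 8 to each $A$ and add up. We obtain
$$\int|F|\,d\mu_T=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\int|F(ya_p)|\,d\mu_T(y)\ll\frac1\Lambda .$$
Together with (10), this proves the proposition. ∎

## 4. Proof of Theorem 3

The group $H$ of Proposition 5 may be a proper subgroup of slowly growing height. To iterate the proposition, we approximate $\mu_H$ by an average of torus measures.

We use the following unfolding identity. Let $H(\mathbb Q)$ act on a countable set $\mathcal X$ with stabilizers $T_x(\mathbb Q)$, where the $T_x$ are plane tori. Let $\Phi(x,h)\ge0$ satisfy $\Phi(\gamma x,\gamma h)=\Phi(x,h)=\Phi(x,th)$ for $\gamma\in H(\mathbb Q)$ and $t\in T_x(\mathbb A)$. Then
$$\int\phi(h)\sum_{x}\Phi(x,h)\,d\mu_H(h)=\sum_{x\in H(\mathbb Q)\backslash\mathcal X}\ \int_{T_x(\mathbb Q)\backslash H(\mathbb A)}\Phi(x,h)\Big(\int\phi(th)\,d\mu_{T_x}(t)\Big)dh.\tag{11}$$

**Lemma 9.** *Let $H$ be a sequence of standard groups with $\Delta=\Delta(H)\to\infty$, and let $\phi$ be a uniformly bounded sequence of continuous functions on $[G]$. There are $\gamma\in G(\mathbb Q)$ and $h\in H(\mathbb A)$ with $g=\gamma h\in\Omega$, and a plane torus $T\subset\gamma H\gamma^{-1}$, such that:*

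1. *$\Delta(T)\le\Delta^{O(1)}$;*
2. *every standard group of height at most $\Delta$ that contains $T$ also contains $\gamma H\gamma^{-1}$;*
3. *$\big|\int\phi(yg)\,d\mu_T(y)\big|\ge\big|\int\phi\,d\mu_H\big|-o(1)$.*

*Proof.* If $H$ is a torus, take any $\gamma h\in\Omega$ and $T=\gamma H\gamma^{-1}$.

Otherwise put $w=\dim W$. Let $j=w-2$ in type O, and $j=w/2-1$ in type U. Let $\mathcal X$ be the set of $x\in W^j$ whose components are linearly independent over $\mathbb Q[J]$. The stabilizer $T_x\subset H$ of such an $x$ is a plane torus.

For $h\in H(\mathbb A)$, let $\mathcal S(h)$ be the set of standard groups $H'\not\supset H$ whose data satisfy two conditions:

* $\|J'\|\le\Delta^2$;
* $b\pi_{W'}$ and $bJ'$ preserve $L_h$ for some positive integer $b\le\Delta^3$.

If $\gamma h\in\Omega$, then $\gamma\mathcal S(h)\gamma^{-1}$ consists of groups of height at most $\Delta^{O(1)}$. For large $\Delta$ it includes every standard group of height at most $\Delta$ that does not contain $\gamma H\gamma^{-1}$. In particular $|\mathcal S(h)|\le\Delta^{O(1)}$.

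Let $R=\Delta^{C_2}$. Put $\Phi(x,h)=1$ if the components of $x\in\mathcal X$ lie in $L_h$ and have length at most $R$, and $T_x$ lies in no member of $\mathcal S(h)$. Otherwise put $\Phi(x,h)=0$. This function has the invariance required in (11), because $T_x(\mathbb A)$ fixes $x$ and commutes with $\pi_{W'}$ and $J'$ whenever $T_x\subset H'$.

We count the $x$ with $\Phi(x,h)=1$. The lattice $W\cap L_h$ has minimum at least $1$ and covolume independent of $h$. It contains $w$ independent vectors of length $O(\Delta)$, obtained by applying an integral multiple of $\pi_W$ to a reduced basis of $L_h$. So the number of $j$-tuples of its vectors of length at most $R$ is
$$N_R\,(1+O(\Delta/R)),$$
where $N_R\gg(R/\Delta)^{wj}$ does not depend on $h$.

For $x\in\mathcal X$, the inclusion $T_x\subset H'$ means that the map $\xi\mapsto\xi x$ is not injective on $\mathfrak h\cap\mathfrak h'$. This is the vanishing of certain minors, which are polynomials in $x$ of bounded degree. If $H'\not\supset H$, they do not all vanish identically, because the conjugates of $\mathfrak t_x$ span $\mathfrak h$. Linear dependence of the components of $x$ is also a proper algebraic condition.

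In a reduced basis of $W\cap L_h$, our tuples have coordinates $O(R)$. So each of these conditions excludes $O(R^{wj-1})$ tuples. For large $C_2$ it follows that, uniformly in $h$,
$$\sum_x\Phi(x,h)=(1+o(1))N_R .$$

Apply (11) to $\phi$ and to the constant function $1$. This yields a pair $(x,h)$ with $\Phi(x,h)=1$ and
$$\Big|\int\phi(th)\,d\mu_{T_x}(t)\Big|\ge\Big|\int\phi\,d\mu_H\Big|-o(1).$$
Choose $\gamma$ with $\gamma h\in\Omega$, and put $T=\gamma T_x\gamma^{-1}$. Properties 2 and 3 hold by construction. Property 1 follows from (1), since $\gamma x$ has height $O(R)$. ∎

We now prove the following statement.

> **(∗)** Let $(H_i)$ be generic, let $(f_i)$ be uniformly smooth and orthogonal in $L^2(\mu_G)$ to all spinor characters, and let $\chi_i$ be spinor characters. Then $\int f_i\chi_i\,d\mu_{H_i}\to0$.

Suppose that (∗) fails. Passing to a subsequence gives a counterexample in which $\dim H_i$ is constant and $|\int f_i\chi_i\,d\mu_{H_i}|\ge\epsilon>0$ for all $i$. Among all such counterexamples choose one of largest dimension, and suppress $i$.

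We have $H\ne G$, so genericity gives $\Delta=\Delta(H)\to\infty$. Apply Lemma 9 to $\phi=f\chi$. The functions $f'(y)=f(yg)$ are again uniformly smooth and orthogonal to the spinor characters.

Now apply Proposition 5 to $T$ and $f'$, with $D$ a fixed power of $\Delta$. On an infinite set of indices, we get a standard group $H'\supset T$ with $\Delta(H')\le\Delta^{1/2}$, and a spinor character $\chi'$ equal to $\chi$ or $\chi\kappa$, such that
$$\Big|\int f'\chi'\,d\mu_{H'}\Big|\ge\epsilon/3 .$$
By property 2, $H'\supset\gamma H\gamma^{-1}$. The inclusion is strict, because $\Delta(\gamma H\gamma^{-1})\asymp\Delta$. Standard groups are connected, so $\dim H'>\dim H$.

Finally, the sequence $(H')$ is generic. Indeed, suppose that a fixed proper standard group $H_0$ contains infinitely many of its terms. For those indices, $\gamma^{-1}H_0\gamma$ contains $H$ and has bounded height by (1). There are only finitely many such groups, which contradicts the genericity of $(H)$.

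We have found a counterexample of larger dimension. This contradiction proves (∗).

Apply (∗) to $f-E_Gf$ for a fixed smooth $f$. Every weak limit $\nu$ of $\mu_{H_i}$ then satisfies $\nu(f)=\nu(E_Gf)$. Translating $f$ by an element of $\operatorname{Spin}(V)(\mathbb A)$ does not change $E_Gf$. Smooth functions are dense in $C([G])$, so Theorem 3 follows. ∎

## 5. The arithmetic consequences

### Proof of Theorem 1

It suffices to consider a sequence of lattices $M$ with $\min M\to\infty$ such that either $n$ is odd or the squarefree part of $\det M$ tends to infinity.

Call $(x,g)$ *admissible* if $g\in G(\mathbb A)$ and $x:M\to L_g$ is a primitive representation. Put $T_x=SO(x(M)^\perp)$. Its invariant $d$ is the squarefree part of $\det M\det L$. Let $\nu_{x,g}$ be the right translate of $\mu_{T_x}$ by $g$. Replacing $(x,g)$ by $(\gamma x,\gamma g)$ with $\gamma\in G(\mathbb Q)$ does not change this measure, so we may take $g\in\Omega$.

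For any sequence of such pairs, $(T_x)$ is generic. To see this, suppose that a fixed proper standard group, with data $W'$ and $J'$, contains infinitely many $T_x$.

* If $W'\ne V$, a fixed nonzero vector of $W'^\perp\cap N_0L$ lies in $\mathbb Qx(M)\cap L_g=x(M)$. This bounds $\min M$.
* If $W'=V$, the group is $U(V,J')$. Then $n$ is even and $d$ is fixed.

Both cases are excluded by our assumptions.

Let $X_L\subset X_{\rm spn}\subset[G]$ be the sets of $g$ for which $L_g$ lies in the proper class, respectively the proper spinor genus, of $L$. Both sets are open and closed, and
$$E_G1_{X_L}=\beta\,1_{X_{\rm spn}},\qquad\beta=\mu_G(X_L)/\mu_G(X_{\rm spn}).$$
By (∗), uniformly over admissible pairs,
$$\nu_{x,g}(X_L)=\beta\,\nu_{x,g}(X_{\rm spn})+o(1).$$

The proper spinor genera form a finite abelian quotient $\mathcal G$ of $G(\mathbb A)$. The image of $\nu_{x,g}$ in $\mathcal G$ is uniform on a coset of a subgroup. So $\nu_{x,g}(X_{\rm spn})$ is either $0$ or at least $1/|\mathcal G|$, and therefore
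$$\nu_{x,g}(X_L)=(\beta+o(1))\,\nu_{x,g}(X_{\rm spn}).\tag{12}$$

If $d\to\infty$, then by §2.3 each fixed nontrivial spinor character eventually has integral zero against $\nu_{x,g}$. In that case (∗) gives, uniformly over admissible pairs,
$$\nu_{x,g}\to\mu_G.\tag{13}$$

By (11), the measure $r(M,L_g)\,d\mu_G(g)$ is a positive superposition of the measures $\nu_{x,g}$ with $(x,g)$ admissible. It gives the sets $X_L$, $X_{\rm spn}$ and $[G]$ the respective masses
$$r(M,L)\,\mu_G(X_L),\qquad r(M,\operatorname{spn}L)\,\mu_G(X_{\rm spn}),\qquad r(M,\operatorname{gen}L).$$
So (12) proves (c), and (13) proves (a).

For (b), the Hasse–Minkowski theorem gives an isometric embedding $x_0:M\to V$. For all but finitely many $p\nmid N$ we may replace $x_p$ by $x_0$. Witt's theorem then gives $g\in G(\mathbb A_f)$ with $g_px_p=x_0$ for all $p$, where a reflection in $x_0(M)^\perp$ corrects the determinant if necessary. The pair $(x_0,g)$ is admissible.

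By (13), the orbit $[T_{x_0}]g$ eventually meets any fixed nonempty open set. So $tg=\gamma k$ for some $t\in T_{x_0}(\mathbb A)$, $\gamma\in G(\mathbb Q)$ and $k\in G(\mathbb A)$ with $k_f$ integral and congruent to $1$ modulo $N$. Then $x=\gamma^{-1}x_0$ equals $k_px_p$ at every prime $p$. It is the required representation. ∎

### Proof of Proposition 2

Let $L=\mathbb Z\oplus A_{15}^+$, where $A_{15}^+$ is the unimodular lattice of rank $15$ and minimum $2$ [CS, Ch. 16]. Then $L$ lies in the genus of $\mathbb Z^{16}$, and this genus is a single spinor genus. Since $L$ has exactly one pair of vectors of norm $1$, it has no automorphism of square $-1$.

Fix $C\ge1$. In $\mathbb Z^{16}=\mathbb Z[i]^8$ there are $\gg X^8/\log X$ vectors of odd prime norm at most $X$. Only $O(X^{15/2})$ of them lie in any given hyperplane. So some vector $v$ of odd prime norm $p$ is orthogonal to no nonzero vector of norm at most $C$.

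All coordinates of $v$ are nonzero and its norm is prime, so the sublattice $\mathbb Z[i]v\cong\langle p,p\rangle$ is primitive. Let $M$ be its orthogonal complement in $\mathbb Z^{16}$. Then $M$ is primitive, has rank $14$ and is stable under $i$. Moreover $\min M>C$ and $M^*/M\cong(\mathbb Z/p)^2$.

Suppose that $M$ embeds primitively in $L$, with orthogonal complement $M'$. Then $L$ is obtained by gluing along an anti-isometry $\varphi:M^*/M\to M'^*/M'$. The Gram matrix of $M'$ is therefore $p$ times a unimodular matrix. So $M'\cong\langle p,p\rangle$, which has a rotation $i'$ of order four.

The special orthogonal group of a nondegenerate plane over $\mathbb F_p$ is cyclic, and the other isometries are reflections. Hence $\varphi i\varphi^{-1}=\pm i'$. Then $(i,\pm i')$ extends to an automorphism of $L$ of square $-1$, a contradiction. Thus $r(M,\operatorname{spn}L)>0$ but $r(M,L)=0$.

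For codimension one, take $M=v^\perp$, which has determinant $p$ and minimum greater than $C$. Its complement in any unimodular lattice of rank $16$ containing it primitively is $\langle p\rangle$, and the gluing is unique up to sign. So that lattice is isometric to $\mathbb Z^{16}$, and again $r(M,L)=0$. ∎

### Proof of Corollary 4

Take $V=B$ with its norm form, so that $\operatorname{Spin}(V)=B^1\times B^1$. There is an isogeny $G\to\mathbf P^2$ sending the map $x\mapsto axb^{-1}$ to $(a,b)$.

Suppress $i$. Choose $\alpha,\beta\in B^\times$ such that $g'=\alpha g$ and $g''=\beta sg$ lie in a fixed compact set. The maps
$$x\mapsto\alpha t\alpha^{-1}\,x\,\beta t^{-1}\beta^{-1}\qquad(t\in\mathbf S)$$
form a plane torus $T\cong\mathbf S$ with field $K$ and fixed space $\alpha K\beta^{-1}$. The law in the corollary is the image of $\mu_T$ in $[\mathbf P]^2$, translated by $(g',g'')$.

Since $|\operatorname{disc}K|\to\infty$, no fixed group of type U contains infinitely many of these tori. Suppose that a fixed proper group of type O does. Then a fixed $x\in B^\times$ equals $\alpha z\beta^{-1}$ with $z\in K^\times$ for infinitely many indices. For these, $g^{-1}zsg=g'^{-1}xg''$ stays bounded, contrary to hypothesis.

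So $(T)$ is generic, and Theorem 3 applies. The image of $B^1(\mathbb A)^2$ is normal in $\mathbf P(\mathbb A)^2$, so the bounded translation by $(g',g'')$ preserves the invariance of the limits. ∎
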